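\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{plain}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}
\theoremstyle{remark}
\newtheorem*{Remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\bR}{\mathbb R}\newcommand{\bZ}{\mathbb Z}
\newcommand{\bT}{\mathbb T}\newcommand{\bP}{\mathbb P}
\newcommand{\sF}{\mathscr F}\newcommand{\sH}{\mathscr H}
\newcommand{\sM}{\mathscr M}\newcommand{\sB}{\mathscr B}
\newcommand{\sV}{\mathscr V}\newcommand{\sZ}{\mathscr Z}
\newcommand{\sD}{\mathscr D}\newcommand{\sE}{\mathscr E}
\newcommand{\sC}{\mathscr C}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\hO}{\hat\Omega}
\newcommand{\one}{\mathbf 1}

\begin{document}
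\title{Noether's theorem and the existence of the stress tensor\\
in complete conformal field theories}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove a quantum Noether theorem for conformal nets with discrete spectrum in
any spacetime dimension $d\geq 3$. Suppose that the theory is defined, in a
locally covariant way, on all closed spatial manifolds, and satisfies Haag duality
there. Then every continuous global symmetry is generated by a conserved pointlike
current affiliated with the net, and the theory has a conserved traceless stress
tensor. No fields, energy bounds, nuclearity estimates or differentiability in the
metric are assumed. The currents are obtained as scaling limits of bounded local
operators.
\end{abstract}

\section{Introduction}\label{sec:intro}
In conformal field theory one usually takes for granted that a continuous symmetry
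comes with a conserved current, and that a local theory has a stress tensor. When
there is no Lagrangian, Noether's argument is unavailable and both statements are
treated as axioms. It is an old problem to derive them from properties of the
local algebras.

A program in two steps goes back to Doplicher and Longo~\cite{Do,DL}. The first
step is to construct local generators of the symmetry. It was carried out
in~\cite{Do,DL,BDL86} under the split property. The second is to recover the
current from local generators in the limit where their localization region shrinks
to a point. This has been done in models in which the current is known beforehand:
by Carpi~\cite{Ca} for the stress tensor of some two-dimensional conformal
theories, and by Morsella and Tomassini~\cite{MT} for free scalar fields in four
dimensions, using a local implementation of the flip on the doubled theory.

The second step needs more than the split property. The rotation of two Maxwell
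fields into each other has no current~\cite{HO}, and there are split conformal
nets without a stress tensor~\cite{Ko,BCM}. Harlow and Ooguri~\cite{HO} proposed
that Noether's theorem should hold in theories which have no topological sectors on
any spatial manifold. Benedetti, Casini and Mag\'an~\cite{BCM} showed that an
action of the symmetry on the classes of operators violating Haag duality excludes
a current, and conjectured that this is the only obstruction. Both proposals
predict that currents exist in \emph{complete} theories, those in which the
additive net satisfies Haag duality. We prove this for conformal theories.

Let $d=n+1\geq3$ and let $G$ be the universal covering of $SO_0(2,d)$. We consider
a net $O\mapsto\sF(O)$ of von Neumann algebras on a separable Hilbert space
$\sH\neq\mathbb C$, indexed by the double cones of Minkowski space, such that:
\begin{enumerate}
\item[(i)] the net is isotonous, local and additive;
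\item[(ii)] the local action of $G$ is implemented by a positive energy unitary
representation $U$, with a cyclic vacuum $\Omega$ which is the only invariant
vector up to a factor;
\item[(iii)] (\emph{discrete spectrum}) the conformal Hamiltonian $L$ has compact
resolvent.
\end{enumerate}
We write $\omega$ for the vacuum state and $\alpha_x=\Ad U(x)$ for the
translations. Dilations are denoted by $\delta_\lambda=\Ad D(\lambda)$, so that
$\delta_\lambda\sF(O)=\sF(\lambda O)$. For an open subset $W$ of the time-zero
plane $\bR^n$, $\sF(W)$ is the algebra generated by the double cones with base in
$W$. The ball of radius $r$ about the origin is $B_r$, and $W^\epsilon$ is the
$\epsilon$-neighbourhood of $W$.

By a \emph{symmetry} we mean a group $\beta_t=\Ad e^{itQ}$ of one of two kinds.
Either it is internal, that is, $e^{itQ}$ fixes $\Omega$, commutes with $U$ and
normalizes every $\sF(O)$; then we put $w=0$. Or $Q$ is the Hamiltonian $P_0$;
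then we put $w=1$. The remaining assumptions are the following.
\begin{enumerate}
\item[(iv)] (\emph{local covariance}) Every closed oriented Riemannian
$n$-manifold $\Sigma$, connected or not, carries a local and additive net
$W\mapsto\sF_\Sigma(W)$ of von Neumann algebras over its open subsets. It acts on
a separable space $\sH_\Sigma$, and $\sF_\Sigma(\Sigma)=B(\sH_\Sigma)$. There is a
continuous unitary group $e^{itQ_\Sigma}$ whose adjoint action maps
$\sF_\Sigma(W)$ into $\sF_\Sigma(W^{|t|})$. An orientation preserving isometry
$\psi:W\to\psi W$ between open subsets of such manifolds, or of $\bR^n$, induces
isomorphisms between the algebras of $W_0$ and $\psi W_0$ for all $W_0\Subset W$.
These respect restriction and composition, intertwine the symmetry as long as
$W_0^{|t|}\Subset W$, and equal $\alpha_x$ for the translations of $\bR^n$.
\item[(v)] (\emph{completeness}) If two open sets $W_1,W_2$ cover the closed
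manifold $\Sigma$, then $\sF_\Sigma(W_1)'\subset\sF_\Sigma(W_2)$.
\end{enumerate}
Assumption (iv) is the part of the framework of Brunetti, Fredenhagen and
Verch~\cite{BFV} which concerns ultrastatic spacetimes $\bR\times\Sigma$, stated
for von Neumann algebras. For internal $\beta$ it says that the symmetry is global
in the sense of~\cite{HO}. We ask for no continuity in the metric, whereas the
approaches to the stress tensor in~\cite{BFV,St} start from differentiability.
Assumption (v) is a weak form of Haag duality. For free scalar fields the two
assumptions come down to local quasi-equivalence of Hadamard states~\cite{Ve} and
Araki's duality theorem~\cite{Ar}. They are expected to hold at the Ising and
$O(N)$ fixed points.

Fields are understood as in Fredenhagen and J\"or\ss~\cite{FJ}. A \emph{hermitian
local field} is an $\sH$-valued tempered distribution $f\mapsto\phi(f)\Omega$ such
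that $\phi(f)\Omega\in\overline{\sF(O)_{\rm sa}\Omega}$ for real $f\in\sD(O)$. The
formula $\phi(f)A'\Omega:=A'\phi(f)\Omega$, $A'\in\sF(O)'$, then defines a
symmetric operator whose closure is affiliated with $\sF(O)$. A bounded operator
is called \emph{smooth} if its orbit under $G$ and $\beta$ is smooth in norm.

We say that $\phi$ is a \emph{density for $Q$} if the following holds. Let
$h=\psi\otimes\chi$ be real, with $\psi\in\sD((-t_0,t_0))$, $\int\psi=1$,
$\chi\in\sD(B_{r'-t_0})$ and $\chi=1$ on $B_{r+t_0}$. Then
\begin{equation}\label{eq:ward}
\langle\phi(h)\Omega,AA'\Omega\rangle-\langle(AA')^*\Omega,\phi(h)\Omega\rangle
=\omega([Q,A]A')
\end{equation}
for all smooth $A\in\sF(B_r)$ and all $A'\in\sF(B_{r'})'$. Equivalently,
$[\phi(h),A]=[Q,A]$ as forms on the domain $\sF(B_{r'})'\Omega$.

Our main result, theorem~\ref{thm:main}, is this. \emph{Under
{\rm(i)--(v)}, an internal charge has a density $j^0$, where $j^\mu$ is a conserved
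primary current of dimension $d-1$. The Hamiltonian has a density $T^{00}$, where
$T^{\mu\nu}$ is a conserved symmetric traceless primary field of dimension $d$.}

Assumptions (iv) and (v) enter only through a property of the doubled theory in
Minkowski space. It expresses that $Q$ is a sum of local terms, without any
condition on their domains.

\begin{definition}\label{def:inner}
The symmetry $\beta$ is \emph{locally inner} if there are $\tau>0$, balls
$W_1,\dots,W_m\subset\bR^n$ of radius less than $1/2$, and strongly continuous
families of unitaries $u_k(t)\in\sF(W_k)$, $|t|\leq\tau$, with the following
property. The automorphisms of $\bigcup_r\sF(B_r)$ defined by
\[
\beta^0_t=\beta_t,\qquad
\beta^k_t=\Ad\Big(\prod_{x\in\bZ^n}\alpha_x(u_k(t))\Big)\circ\beta^{k-1}_t
\]
satisfy, for $|s|,|t|,|s+t|\leq\tau$,
\[
u_k(s+t)=u_k(s)\,\beta^{k-1}_s(u_k(t)),\qquad\beta^m_t=\id .
\]
\end{definition}

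The cocycles $u_k$ will come from abstract equivalences of representations. Like
the canonical local generators of~\cite{BDL86}, they are beyond direct control,
and their generators need not even have a vacuum expectation value. Most of the
work consists in showing that they can be rearranged into regular ones.

Section~\ref{sec:estimates} contains two estimates valid for all nets satisfying
(i)--(iii). In section~\ref{sec:density} we convert the cocycles into commuting
local charges, and use a multiscale argument to replace these by bounded
operators. Section~\ref{sec:currents} treats the pointlike limit. In
appendix~\ref{app:double} we show that (iv) and (v) make the symmetry of the
doubled theory locally inner.

\section{Decoupling of rare events and pointlike expansions}\label{sec:estimates}
Throughout this section and the next only (i)--(iii) are assumed. The letter $C$
denotes constants which may change from line to line.

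Let $\Delta$ and $J$ be the modular operator and conjugation of
$(\sF(B_1),\Omega)$. By~\cite[thm.~2.3]{BGL}, $\Delta^{it}$ is the one-parameter
group of conformal transformations associated with the double cone over $B_1$. In
particular the algebras of double cones are type III factors. For $A\in\sF(B_1)$
put
\[
\iota(A)=\Delta^{1/4}A\Omega,\qquad\|A\|_\sharp=\|A\Omega\|+\|A^*\Omega\|.
\]
The map $\iota$ has dense range, $\iota(A^*)=J\iota(A)$, and $\|\iota(A)\|$ is
bounded both by $\|A\|$ and by $\|A\|_\sharp$.

We use two results of Buchholz, D'Antoni and Longo on positive energy
representations of the covering of $SL(2,\bR)$~\cite[secs.~2 and~4]{BDL07}.
Applied to the subgroup of $G$ which acts on the time axis, they read
\begin{equation}\label{eq:bdl}
\iota(\delta_\lambda A)=\lambda^L\iota(A)\quad(0<\lambda\leq1),\qquad
\|e^{-2P_0}\Delta^{-1/8}\|\leq1 .
\end{equation}
The first shows that $J$ commutes with $L$. We denote by $E_\nu$ and $E_{\leq N}$
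the spectral projections of $L$, and by $\sV$ the linear span of its eigenvectors.
These are smooth vectors for $G$, and $E_0\sH=\mathbb C\Omega$.

If $L\xi=\nu\xi$ and $N\geq\nu$, we call $A\in\sF(B_1)$ a \emph{representative of
$\xi$ of order $N$} when $E_{\leq N}\iota(A)=\xi$. Since $E_{\leq N}$ has finite
rank, representatives exist. By~\eqref{eq:bdl} the set $\iota(\sF(B_{1/4}))$ is
still dense, so they may be taken smooth and in $\sF(B_{1/2})$. If $J\xi=\xi$ they
may be taken self-adjoint.

The first lemma says that two rare events at well separated places seldom occur
together. What matters is that the exponent exceeds the value $1/2$ given by the
Cauchy--Schwarz inequality.

\begin{lemma}\label{lem:decouple}
For every $N$ there is a constant $C$ with the following property. If $R\geq1$,
$\varrho$ is a positive functional on $\sF(B_R)$ with $\varrho\leq\omega$, and
$A\in\sF(B_1)$ satisfies $0\leq A\leq1$, then
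\[
\varrho(A)\leq C\big(\varrho(1)\,\omega(A)\big)^{3/4}+CR^{-N}.
\]
\end{lemma}

\begin{proof}
We first show that for each eigenvector $\xi$ of $L$
\begin{equation}\label{eq:Lp}
|\langle\xi,\iota(A)\rangle|\leq C_\xi\,\omega(A)^{3/4},\qquad0\leq A\leq1 .
\end{equation}
This is clear for $\xi=\Omega$. Let the eigenvalue be $\nu>0$, and let $Y$
represent $\xi$ to order $4\nu$. By~\eqref{eq:bdl},
$\|\iota(\delta_\lambda Y)-\lambda^\nu\xi\|\leq\lambda^{4\nu}\|Y\|$. The functional
$\langle\iota(A),\iota(\cdot)\rangle=\langle JA\Omega,\cdot\,\Omega\rangle$ is
positive and has norm $\omega(A)$. Therefore
\[
|\langle\xi,\iota(A)\rangle|\leq\|Y\|\big(\lambda^{-\nu}\omega(A)+\lambda^{3\nu}\big),
\]
and the choice $\lambda^\nu=\omega(A)^{1/4}$ gives~\eqref{eq:Lp}.

The functional $\varrho\circ\delta_R$ on $\sF(B_1)$ is dominated by $\omega$. Hence
it equals $\langle\iota(A_1),\iota(\cdot)\rangle$ for some $A_1\in\sF(B_1)$ with
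$0\leq A_1\leq1$ and $\omega(A_1)=\varrho(1)$. Thus
$\varrho(A)=\langle\iota(A_1),R^{-L}\iota(A)\rangle$. The spectrum of $L$ above $N$
contributes at most $R^{-N}$. To the finitely many remaining terms we
apply~\eqref{eq:Lp}, for $A$ and for $A_1$.
\end{proof}

The second lemma is a version of the construction of pointlike fields by scaling
in~\cite{FJ}. Let $\|\Psi\|_{-k}=\|(1+P_0)^{-k}\Psi\|$, and let $\sH_{-\infty}$ be
the union of the completions of $\sH$ in these norms. We denote by $\mathfrak g$
the complexified Lie algebra of $G$, whose real elements act as skew-symmetric
operators. The real element $\mathfrak d$ is defined by
$D(\lambda)=\lambda^{\mathfrak d}$.

\begin{lemma}\label{lem:fields}
There is a linear map $\phi:\sV\to\sH_{-\infty}$, commuting with spatial
rotations, with the following properties.
\begin{enumerate}
\item[(a)] For every $N\in\mathbb N$ there is $C$ such that, for $A\in\sF(B_1)$ and
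$0<\lambda\leq1$,
\[
\Big\|\delta_\lambda(A)\Omega-\sum_{\nu\leq N}\lambda^\nu\phi(E_\nu\iota(A))\Big\|_{-3N}
\leq C\lambda^{N/2}\|A\|_\sharp .
\]
\item[(b)] If $J\xi=\xi$, then $\phi_\xi(f)\Omega:=\int f(x)U(x)\phi(\xi)\,dx$ is a
hermitian local field.
\item[(c)] There is an automorphism $c$ of $\mathfrak g$ with $c(\mathfrak d)=L$
such that $X\phi(\xi)=\phi(c(X)\xi)$, weakly on smooth vectors. For real $X$,
$c(X)$ commutes with $J$ on $\sV$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose first that $E_{\leq N}\iota(A)=0$. By~\eqref{eq:bdl},
\[
\|e^{-2P_0}\delta_\lambda(A)\Omega\|\leq\|\Delta^{1/8}\delta_\lambda(A)\Omega\|
\leq\|A\Omega\|^{1/2}\|\lambda^L\iota(A)\|^{1/2}\leq\lambda^{N/2}\|A\|_\sharp .
\]
By scaling,
$\|\one(P_0\leq\mu)\delta_\lambda(A)\Omega\|\leq e^2(\lambda\mu)^{N/2}\|A\|_\sharp$
for $\lambda\mu\leq1$, and this is trivially true for $\lambda\mu>1$. Summing over
dyadic values of $\mu$ gives
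\begin{equation}\label{eq:high}
\|\delta_\lambda(A)\Omega\|_{-N}\leq C\lambda^{N/2}\|A\|_\sharp .
\end{equation}

Now let $L\xi=\nu\xi$ and let $A$ represent $\xi$ to order $N>2\nu$. For
$\mu\in[1/2,1]$, estimate~\eqref{eq:high} applies to $\mu^{-\nu}\delta_\mu(A)-A$.
Hence the limit
\begin{equation}\label{eq:phi}
\phi(\xi):=\lim_{\lambda\to0}\lambda^{-\nu}\delta_\lambda(A)\Omega
\end{equation}
exists in $\|\cdot\|_{-N}$, with error $O(\lambda^{N/2-\nu})$. Again
by~\eqref{eq:high}, it does not depend on $A$ or $N$. Rotations commute with
$\Delta$ and $D(\lambda)$, hence with $\phi$.

(a) Take an orthonormal eigenbasis $\xi_i$ of $E_{\leq N}\sH$ and representatives
$A_i$ of order $3N$. Apply~\eqref{eq:phi} to the $A_i$, and~\eqref{eq:high} to
$A-\sum_i\langle\xi_i,\iota(A)\rangle A_i$.

(b) Take $A=A^*$ in~\eqref{eq:phi}. Smearing with a Schwartz function maps each
completion continuously into $\sH$. So $\phi_\xi(f)\Omega$ is the norm limit of
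$\lambda^{-\nu}\int f(x)\alpha_x\delta_\lambda(A)\,dx\,\Omega$. For real
$f\in\sD(O)$ and small $\lambda$ these vectors lie in $\sF(O)_{\rm sa}\Omega$.

(c) The function $t\mapsto\Delta^{it}X\Delta^{-it}\in\mathfrak g$ is entire. Let
$c(X)$ be its value at $t=-i/4$. For smooth $A\in\sF(B_{1/2})$, analytic
continuation gives $\iota([X,A])=c(X)\iota(A)$, weakly on smooth vectors. This
yields $c(\mathfrak d)=L$ by~\eqref{eq:bdl}. It also yields the statement on $J$,
because $[X,A]^*=[X,A^*]$ for real $X$.

We may assume $[\mathfrak d,X]=\epsilon X$ with $\epsilon\in\{0,\pm1\}$. Then $c(X)$
shifts $L$ by $\epsilon$. If $A$ represents $\xi$ to a large order $N$, then
$[X,A]$ represents $c(X)\xi$ to order $N-1$. It remains to let $\lambda\to0$ in
$X\lambda^{-\nu}\delta_\lambda(A)\Omega=\lambda^{-\nu-\epsilon}\delta_\lambda([X,A])\Omega$.
\end{proof}

\section{From local cocycles to bounded charge densities}\label{sec:density}
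In this section $\beta$ is locally inner. We begin by attaching a clock to each
lattice site, so that the charge can be read from commuting variables. Ancillas
are used in a similar way to make lattice symmetries on-site in~\cite{SS,TPF}.

Fix a unit vector $f\in\sD((-\tau/8,\tau/8))\subset L^2(\bR)$. On
$\sH\otimes\bigotimes_{x\in\bZ^n}(L^2(\bR),f)$ consider the vector
$\hO=\Omega\otimes\bigotimes_xf$ and the algebras
\[
\sM(W)=\sF(W)\,\bar\otimes\bigotimes_{x\in W\cap\bZ^n}B(L^2(\bR)).
\]
Let $\sE:\sM(W)\to\sF(W)$ be the slice map given by the state $\bigotimes f$. The
maps $\beta^k_t$ are extended so as to act trivially on the clocks. Let $t_x$ be
the position of the clock at $x$, let $p_x=i\,\partial/\partial t_x$, and let
$\sigma_s=\Ad\prod_xe^{isp_x}$, so that $\sigma_s(t_x)=t_x-s$. Finally let $\Pi$ be
the projection onto the subspace where $|t_x|\leq\tau/4$ for all $x$.

Given a family $\theta=(\theta_x)$, where $\theta_x$ is a function of $t_x$ with
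values in $[-\tau,\tau]$, define
\[
\Theta_k[\theta]=\Ad\prod_x\alpha_x(u_k)(\theta_x),\qquad
\Theta[\theta]=\Theta_m[\theta]\circ\dots\circ\Theta_1[\theta].
\]
Here $\alpha_x(u_k)(\theta_x)$ is the operator of multiplication by the function
$t_x\mapsto\alpha_x(u_k(\theta_x))$. The factors in each product commute. So the
cocycle identity gives
$\Theta_k[\theta+s]=\beta^k_s\,\Theta_k[\theta]\,(\beta^{k-1}_s)^{-1}$ for
$|\theta_x|,|s|\leq\tau/2$. Since $\beta^m=\id$, it follows that
\begin{equation}\label{eq:shift}
\Theta[\theta+s]=\Theta[\theta]\,\beta_{-s}.
\end{equation}

From now on $\theta_x=\max(-\tau/2,\min(t_x,\tau/2))$ and $\Theta=\Theta[\theta]$.
There is $\rho$ such that $\Theta^{\pm1}$ map $\sM(W)$ into $\sM(W^\rho)$ for every
ball $W$. Define self-adjoint operators $q_x$ by
\[
e^{isq_x}=\Theta^{-1}(e^{isp_x}).
\]
They commute, and $q_x$ is localized within a fixed distance of $x$. We regard them
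as random variables, with the translation invariant law $\bP$ given by $\hO$, and
we identify events with spectral projections. Nothing is known about the tails
of~$q_x$.

A variable $Z$ is called \emph{adapted} to a ball $W$ if
$Z=\sum_{x\in\Lambda}q_x+g$, where $\Lambda\supset W^\rho\cap\bZ^n$ is finite and
$g$ is a real Borel function of finitely many $q_y$ with $y\notin\Lambda$. Such a
variable is a local generator of the symmetry, in the following sense.

\begin{lemma}\label{lem:adapted}
Let $Z$ be adapted to $W$ and let $|s|\leq\tau/8$.
\begin{enumerate}
\item[(a)] $e^{isZ}Ae^{-isZ}\Pi=\beta_s(A)\Pi$ for $A\in\sF(W)$.
\item[(b)] Let $\bar p$ be the sum of the $p_x$ over a finite set containing
$W\cap\bZ^n$. Then $e^{-isZ}e^{is\bar p}\hO$ and $\hO$ induce the same state
on~$\sM(W)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $Y\in\sM(W)$ the operator $\Theta(Y)$ involves only clocks in $\Lambda$. Hence
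\[
e^{isZ}Ye^{-isZ}=\Theta^{-1}\sigma_s\Theta(Y)
=\Theta[\theta]^{-1}\,\Theta[\sigma_s\theta]\,\sigma_s(Y).
\]
The unitaries defining $\Theta[\,\cdot\,]$ commute with $\Pi$, and
$\sigma_s(\theta_x)=\theta_x-s$ on the range of $\Pi$. By~\eqref{eq:shift},
\[
\Pi e^{isZ}Ye^{-isZ}\Pi=\Pi\,\beta_s\sigma_s(Y)\,\Pi .
\]
For $Y\in\sF(W)$ both compressed operators commute with $\Pi$, which gives (a).
For (b), evaluate in the vector $e^{is\bar p}\hO$, which lies in the range of
$\Pi$. Then use $\sigma_s(Y)=e^{is\bar p}Ye^{-is\bar p}$ and
$\omega\circ\beta_s=\omega$.
\end{proof}

The vacuum is neutral, so a large charge in a ball can be detected from outside
the ball. It therefore decouples from a rare event near the centre, just as a
distant event does. This is the content of part (b) of the next lemma.

\begin{lemma}\label{lem:rare}
For every $N$ there is $C$ with the following property. Let $W_1\subset W_2$ be
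concentric balls whose radii have ratio $R$, and let $e\in\sM(W_1)$ be an event.
\begin{enumerate}
\item[(a)] If the event $e'$ commutes with $\sM(W_2)$, then
\[
\bP(e\cap e')\leq C\big(\bP(e)\bP(e')\big)^{3/4}+CR^{-N}.
\]
\item[(b)] Let $Z$ be adapted to $W_2$ and affiliated with $\sM(W_3)$, where the
ball $W_3\supset W_2$ contains at most $V$ lattice sites, $V\geq1$. Then for $M>0$
\[
\bP\big(e\cap\{|Z|>4M\}\big)\leq C\big(\bP(e)\,\bP(|Z|>M)\big)^{3/4}
+CR^{-N}+C(V/M)^N .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that a vector $\Psi$ satisfies $\|Y\Psi\|\leq\kappa\|Y\hO\|$ for all
$Y\in\sM(W_2)$. The state $\bigotimes f$ is pure, so the clocks in $W_2$ are in
this same state in $\Psi$. Thus
$\langle\Psi,e\Psi\rangle=\langle\Psi,\sE(e)\Psi\rangle$. Lemma~\ref{lem:decouple},
translated and rescaled, gives
\begin{equation}\label{eq:dominated}
\|e\Psi\|^2\leq C_\kappa\big(\|\Psi\|^2\,\bP(e)\big)^{3/4}+C_\kappa R^{-N}.
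\end{equation}
Part (a) is the case $\Psi=e'\hO$.

For (b) we may assume that $\epsilon:=(V/M)^N\leq1$. Fix a Schwartz function $g$
such that $\int g(s)e^{isv}ds$ equals $1$ for $|v|\leq2$ and $0$ for $|v|\geq3$.
Let $\bar p$ be the sum of the $p_x$ over $W_3$, and put
\[
\Psi=\hO-\int_{|s|\leq\tau/8}Mg(Ms)\,e^{-isZ}e^{is\bar p}\hO\,ds .
\]
By lemma~\ref{lem:adapted}(b), $\Psi$ satisfies the hypothesis
of~\eqref{eq:dominated} with $\kappa=1+\|g\|_1$.

Since $f$ is smooth, $\|\bar p^{\,N}\hO\|\leq CV^N$. At the cost of an error
$O(\epsilon)$ we may therefore replace $\hO$ by $\one(|\bar p|\leq M)\hO$ in the
definition of $\Psi$, and extend the integral to all of $\bR$. A spectral value of
$\bar p$ in $[-M,M]$ differs by at most $2M$ from one of $Z$ in $[-M,M]$, and by
at least $3M$ from one of $Z$ outside $[-4M,4M]$. Consequently
\begin{equation}\label{eq:filter}
\one(|Z|\leq M)\Psi=O(\epsilon),\qquad\one(|Z|>4M)(\Psi-\hO)=O(\epsilon).
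\end{equation}

Next, $Z$ has the same law in $e^{is\bar p}\hO$ as in $\hO$, for $|s|\leq\tau/8$.
To see this, apply lemma~\ref{lem:adapted}(b) to any variable adapted to $W_3$,
and note that it commutes with $Z$. With the first relation in~\eqref{eq:filter}
this gives $\|\Psi\|\leq\kappa\,\bP(|Z|>M)^{1/2}+O(\epsilon)$. Since $e$ commutes
with $Z$, the second relation gives
$\|e\,\one(|Z|>4M)\hO\|\leq\|e\Psi\|+O(\epsilon)$. Now apply~\eqref{eq:dominated}.
\end{proof}

We now group the charges into larger and larger blocks, moving nearby large values
into the same block so that they can cancel. The scheme is modelled on
renormalization group decoders for quantum codes, such as that of~\cite{BH}. Given
a large integer $R_0$ and $M_0\geq1$, put
\[
R_{k+1}=\lceil R_k^{5/4}\rceil,\qquad\ell_0=1,\qquad\ell_{k+1}=R_k\ell_k,\qquad
M_k=M_0\,\ell_k^{\,n+1}.
\]
Then $\ell_{k+1}\leq R_k^5$. On $\bZ^n$ we use the sup norm.

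Variables $q^k_z$, $z\in\bZ^n$, are defined recursively, starting from $q^0=q$.
Call $z$ \emph{$k$-bad} if $|q^k_z|>M_k$, and \emph{$k$-good} otherwise. For good
$z$ let $\gamma_k(z)=z$. For bad $z$ let $\gamma_k(z)$ be the lexicographically
first bad site within distance $R_k$ of $z$. Set
\[
q^{k+1}_y=\sum_{z:\ \lfloor\gamma_k(z)/R_k\rfloor=y}q^k_z .
\]
The probability $\varepsilon_k$ that a site is $k$-bad does not depend on the site.

Each $q_x$ is thus assigned to one site $\pi_k(x)$ of level $k$, and
$q^k_z=\sum_{\pi_k(x)=z}q_x$. One step moves a charge by at most $2\ell_{k+1}$, and
the charges sent to $y$ are determined by the $q^k_z$ with $|z-R_ky|\leq3R_k$. By
induction, if $R_0\geq4$, we have $|\ell_k\pi_k(x)-x|\leq3\ell_k$, and both $q^k_z$
and the events $\{\pi_k(x)=z\}$ depend only on the $q_y$ with
$|y-\ell_kz|\leq4\ell_k$. In particular $\pi_k(x)$ depends only on the $q_y$ with
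$|y-x|\leq7\ell_k$. It follows that, for a finite set $S$,
\begin{equation}\label{eq:blockadapted}
\sum_{z\in S}q^k_z\ \text{ is adapted to }W\text{ if }\
S\supset\{z:\operatorname{dist}(\ell_kz,W^\rho)\leq10\ell_k\}.
\end{equation}
Indeed, the sites within $7\ell_k$ of $\Lambda=W^\rho\cap\bZ^n$ are always assigned
to $S$, and the assignment of the others does not depend on the variables
in~$\Lambda$.

\begin{lemma}\label{lem:rg}
For every $b>0$ one can choose $R_0$ and $M_0$ so that
$\varepsilon_k\leq\ell_{k+1}^{-b}$ for all~$k$.
\end{lemma}

\begin{proof}
Write $R=R_k$, $M=M_{k+1}/5$, $S=\{|z|\leq4R\}$ and $Z=\sum_{z\in S}q^k_z$. For
large $R_0$ we have $|S|M_k\leq M$, and hence $\bP(|Z|>M)\leq|S|\varepsilon_k$.

Suppose that $0$ is $(k+1)$-bad. We claim that one of the following holds:
\begin{enumerate}
\item[(1)] $S$ contains two $k$-bad sites $z,z'$ with $|z-z'|>R$;
\item[(2)] there is a $k$-bad site $z$ with $|z|\leq2R$, and $|Z|>4M$.
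\end{enumerate}
Only sites with $|z|\leq2R$ contribute to $q^{k+1}_0$, and the good ones contribute
at most $M$. So some bad site $z$ contributes. If (1) fails, all bad sites of $S$
lie in $\{|z|\leq3R\}$, and $\gamma_k$ takes the same value on all of them. Then
they all contribute, so $Z-q_0^{k+1}$ is a sum over good sites of $S$. This gives
$|Z|>5M-M$, and the claim follows.

In both cases we apply lemma~\ref{lem:rare} to the event that $z$ is $k$-bad. The
balls are centred at $\ell_kz$, with radius $C\ell_k$ for $W_1$, $\ell_{k+1}/2$ for
$W_2$, and $C\ell_{k+1}$ for $W_3$. For large $R_0$, the event that $z'$ is bad
commutes with $\sM(W_2)$ in case (1), and $Z$ is adapted to $W_2$
by~\eqref{eq:blockadapted} in case (2). Moreover $V/M\leq C/\ell_{k+1}\leq C/R$.
Summing over $z$ and $z'$, we obtain
\[
\varepsilon_{k+1}\leq C_NR_k^{2n}\big(\varepsilon_k^{3/2}+R_k^{-N}\big),
\]
where $C_N$ is independent of $k$, $R_0$ and $M_0$.

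Fix $a>\max(8n,5b)$ and $N\geq3a/2$. Take $R_0$ so large that also
$R_0^{a/4-2n}\geq2^{a+1}C_N$. Then $\varepsilon_k\leq R_k^{-a}$ implies
$\varepsilon_{k+1}\leq(2R_k^{5/4})^{-a}\leq R_{k+1}^{-a}$. Since $q_0$ is almost
surely finite, $\varepsilon_0\leq R_0^{-a}$ holds for large $M_0$. Hence
$\varepsilon_k\leq R_k^{-a}\leq\ell_{k+1}^{-b}$ for all $k$.
\end{proof}

\begin{proposition}\label{prop:density}
For every $a>0$ there are radii $\rho_k\geq1$ with $\rho_{k+1}\geq2\rho_k$, and
self-adjoint operators $Y_k\in\sF(B_{\rho_k})$ with $\|Y_k\Omega\|\leq C\rho_k^{-a}$,
such that
\begin{equation}\label{eq:scaling}
\omega([Q,A]A')=\lim_{\lambda\to0}\frac1{\lambda^{n+w}}\int_{\bR^n}
\omega\big([\alpha_x\delta_\lambda(Y(\lambda)),A]A'\big)\,dx,\qquad
Y(\lambda)=\sum_{\rho_k\leq\lambda^{-1/2}}Y_k,
\end{equation}
whenever $r<r'$, $A\in\sF(B_r)$ is smooth and $A'\in\sF(B_{r'})'$.
\end{proposition}

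\begin{proof}
We use lemma~\ref{lem:rg} with $b$ large in terms of $a$ and $n$. Let
$\bar q^k_z=q^k_z\,\one(|q^k_z|\leq M_k)$, and put
\[
y_0=\bar q^0_0,\qquad
y_{k+1}=\bar q^{k+1}_0-\sum_{\lfloor z/R_k\rfloor=0}\bar q^k_z,\qquad
Y_k=\ell_k^{-n}\sE(y_k).
\]
Then $Y_k\in\sF(B_{\rho_k})$, where $\rho_k$ is a fixed multiple of $\ell_k$. We
have $|y_{k+1}|\leq2M_{k+1}$, and $y_{k+1}=0$ unless some site with $|z|\leq2R_k$
is $k$-bad. So $\|y_{k+1}\hO\|\leq C\ell_{k+1}^{\,2n+1-b/2}$, which gives the bound
on $\|Y_k\Omega\|$.

For small $\lambda$ let $k$ be the largest index with $\rho_k\leq\lambda^{-1/2}$.
Then $\varepsilon_k\leq C\lambda^{b/2}$. For $x\in[0,\ell_k)^n$ put
$A_1=\alpha_{-x}\delta_{1/\lambda}(A)$ and $A_1'=\alpha_{-x}\delta_{1/\lambda}(A')$.
Let $S$ be the set of $z$ with $\ell_kz\in B_{(r+r')/2\lambda}$, and let
\[
Z=\sum_{z\in S}q^k_z,\qquad\bar Z=\sum_{z\in S}\bar q^k_z .
\]
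For small $\lambda$, both variables commute with $A_1'$, the $\bar q^k_z$ with
$z\notin S$ commute with $A_1$, and $Z$ is adapted to a ball in which $A_1$ is
localized. Furthermore
\[
\|\bar Z\|\leq C\lambda^{-n-1},\qquad
\eta:=\bP(Z\neq\bar Z)^{1/2}\leq C\lambda^{b/4-n/2}.
\]

By lemma~\ref{lem:adapted}(a), for small $s>0$,
\[
\langle\hO,[e^{isZ},A_1]A_1'\hO\rangle
=\langle e^{-isZ}\hO,(A_1-\beta_{-s}(A_1))A_1'\hO\rangle .
\]
After commuting $e^{isZ}$ past $A_1'$, every exponential acts directly on $\hO$. So
replacing $Z$ by $\bar Z$ changes each side by $O(\eta)$. Expanding to first order
in $s$ and dividing by $is$, we find
\[
\omega([\sE(\bar Z),A_1]A_1')=\omega([Q,A_1]A_1')+O(s\lambda^{-2n-2}+\eta/s).
\]
With $s=\lambda^{2n+4}$ and $b\geq10n+24$ the error is $O(\lambda^2)$, uniformly
in~$x$.

On the right, $\omega([Q,A_1]A_1')=\lambda^w\omega([Q,A]A')$. On the left we may
extend the sum defining $\bar Z$ to all $z$. By telescoping, the left side is then
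\[
\sum_{i\leq k}\sum_{z\in\bZ^n}\omega\big([\alpha_{\ell_iz}(\sE(y_i)),A_1]A_1'\big),
\]
where only finitely many terms are nonzero. Its average over $x\in[0,\ell_k)^n$ is
\[
\int_{\bR^n}\omega\big([\alpha_x(Y(\lambda)),\delta_{1/\lambda}A]\,\delta_{1/\lambda}A'\big)dx
=\lambda^{-n}\int_{\bR^n}\omega\big([\alpha_x\delta_\lambda(Y(\lambda)),A]A'\big)dx .
\]
Division by $\lambda^w$ gives~\eqref{eq:scaling}.
\end{proof}

\section{Reconstruction of the currents and of the stress tensor}\label{sec:currents}
Formula~\eqref{eq:scaling} is a pointlike limit of the kind envisaged
in~\cite{DL,MT}. We now identify the field which it defines.

We recall some standard facts on positive energy representations of
$G$~\cite{Ma,Mi}. The commuting operators $c(P_\mu)$ raise $L$ by one. They
generate $\sV$ from the \emph{primary} vectors, those annihilated by the lowering
operators $c(K_\mu)$, where $K_\mu$ are the special conformal generators. The
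primaries of dimension $\nu$ carry a representation of $\mathfrak{so}(d)$. An
irreducible component contains a vector fixed by the spatial rotations only if it
consists of the symmetric traceless tensors of some rank $s$, and that vector is
then a multiple of the component $0\cdots0$. On the module generated by such a
primary the quadratic Casimir operator is
\[
\sC=\nu(\nu-d)+s(s+d-2).
\]
On the adjoint representation it equals $2d$. For $s\geq1$ unitarity requires
$\nu\geq s+d-2$, and in case of equality the divergence of the tensor vanishes.

\begin{theorem}\label{thm:inner}
Let $\sF$ satisfy {\rm(i)--(iii)} and let $\beta$ be locally inner. Then there is a
conserved, symmetric traceless, primary tensor of hermitian local fields, of rank
$1+w$ and dimension $d-1+w$, whose component $0\cdots0$ is a density for $Q$.
\end{theorem}

\begin{proof}
Apply proposition~\ref{prop:density} with $a=2N$, where $N=2d+2$. Put
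$Y_k'=\delta_{1/\rho_k}(Y_k)\in\sF(B_1)$ and
\[
\xi_\nu=\sum_k\rho_k^{\,\nu}E_\nu\iota(Y_k'),\qquad\nu\leq N .
\]
The series converges, and its tail over $\rho_k>\lambda^{-1/2}$ is
$O(\lambda^{N/2})$. Applying lemma~\ref{lem:fields}(a) to
$\delta_\lambda(Y_k)=\delta_{\lambda\rho_k}(Y_k')$ and summing over $k$, we get
\begin{equation}\label{eq:expansion}
\delta_\lambda(Y(\lambda))\Omega=\sum_{\nu\leq N}\lambda^\nu\phi(\xi_\nu)+O(\lambda^{d+1})
\quad\text{in }\|\cdot\|_{-3N}.
\end{equation}

Fix $r<r'$ and a real $\chi\in\sD(B_{r'})$ with $\chi=1$ on $B_r$. Let $\sZ$ be the
span of the tensors $A\otimes A'$ of smooth operators, where $A\in\sF(B_{r_1})$ for
some $r_1<r$ and $A'\in\sF(B_{r_2})'$ for some $r_2>r'$. This space is stable under
$\mathfrak g$, which acts by commutators, and under rotations and adjoints. For
$Z\in\sZ$, which we also regard as an operator by multiplying the two factors,
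define linear functionals by
\begin{align*}
\Gamma_Q(A\otimes A')&=\omega([Q,A]A'),\\
\Phi_\xi(Z)&=\int_{\bR^n}\chi(x)\Big(\langle U(x)\phi(J\xi),Z\Omega\rangle
-\langle Z^*\Omega,U(x)\phi(\xi)\rangle\Big)dx .
\end{align*}
By~\eqref{eq:phi} and locality, the bracket vanishes for $r\leq|x|\leq r'$. So
$\Phi_\xi$ does not depend on $\chi$. For small $\lambda$ the integral
in~\eqref{eq:scaling} equals
$\int\chi(x)\,\omega([\alpha_x\delta_\lambda(Y(\lambda)),AA'])\,dx$. Since
$J\xi_\nu=\xi_\nu$, equation~\eqref{eq:expansion} gives
\[
\Gamma_Q(Z)=\sum_{\nu\leq N}\lambda^{\nu-n-w}\Phi_{\xi_\nu}(Z)+o(1).
\]
A finite sum of powers of $\lambda$ which converges as $\lambda\to0$ converges to
its constant term. Hence
\begin{equation}\label{eq:xi}
\Gamma_Q=\Phi_\xi
\end{equation}
for a vector $\xi$ with $L\xi=(n+w)\xi$, which does not depend on $r$ and $r'$.

We next modify $\xi$ in four ways, each of which preserves~\eqref{eq:xi}.

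First, for a spatial index $i$ the functional $\Phi_{c(P_i)\zeta}$ vanishes for all
$\zeta\in\sV$. This follows from lemma~\ref{lem:fields}(c) and an integration by
parts, since $\partial_i\chi$ is supported where the bracket vanishes. So we may
assume that
\[
\xi=\sum_{k\geq0}c(iP_0)^k\zeta_k,\qquad\zeta_k\text{ primary of dimension }n+w-k .
\]
Second, $\Gamma_Q$ is rotation invariant, so we may average the $\zeta_k$ over
rotations. Third, $\overline{\Gamma_Q(Z)}=-\Gamma_Q(Z^*)$ and
$\overline{\Phi_\xi(Z)}=-\Phi_{J\xi}(Z^*)$, so we may assume $J\zeta_k=\zeta_k$.

Fourth, invariance of $\omega$ gives $\Gamma_Q(X\cdot Z)=\Gamma_{[Q,X]}(Z)$ for
$X\in\mathfrak g$. As $Q$ lies in the trivial representation for $w=0$ and in the
adjoint one for $w=1$, we get $\Gamma_Q(\sC\cdot Z)=2dw\,\Gamma_Q(Z)$. On the other
hand $\sC$ is symmetric, commutes with $U(x)$ and is fixed by $c$, so that
$\Phi_\xi(\sC\cdot Z)=\Phi_{\sC\xi}(Z)$. Applying a suitable polynomial in $\sC$,
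we may assume that $\sC\zeta_k=2dw\,\zeta_k$.

Each $\zeta_k$ is now a sum of components of symmetric traceless tensors with
\[
\nu(\nu-d)+s(s+d-2)=2dw,\qquad0\leq\nu=d-1+w-k .
\]
If $s=0$, this forces $w=0$ and $\nu=0$. The primary is then a multiple of
$\Omega$ and $k>0$, so the term vanishes. If $s\geq1$, the unitarity bound gives
$s\leq1+w$. The case $w=s=1$ is excluded, because the left side is then at most
$d-1$. So $s=1+w$, and the unitarity bound gives $k=0$.

Thus $\xi$ is the component $0\cdots0$ of a primary tensor of rank $1+w$ which
saturates the unitarity bound. The other components are obtained by applying
$c(X)$ for real Lorentz generators $X$, and so they are fixed by $J$. By
lemma~\ref{lem:fields}(b) and (c), the corresponding fields are hermitian and
local, and form a conserved primary tensor.

It remains to check~\eqref{eq:ward}. Let $h=\psi\otimes\chi$, $A$ and $A'$ be as
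there, and suppose first that $A'$ is smooth. Apply~\eqref{eq:xi}, with radii
$r+t_0$ and $r'-t_0$, to the translate of $A\otimes A'$ by the time $-t$, for
$t\in\operatorname{supp}\psi$. The left side does not depend on $t$, and
integration against $\psi(t)$ gives~\eqref{eq:ward}. Since $\psi$ has compact
support, the argument also applies to smooth $A'\in\sF(B_{r'-\epsilon})'$ for small
$\epsilon$. A general $A'$ is a $*$-strong limit of these.
\end{proof}

\begin{Remark}
Theorem~\ref{thm:inner} refers only to Minkowski space. For instance, suppose that
an internal symmetry leaves invariant a local type I factor $\mathscr N$ whose
translates $\alpha_x(\mathscr N)$, $x\in\bZ^n$, commute, and that every local
algebra lies in the algebra generated by finitely many of them. This is a lattice
version of the split property. The symmetry is then locally inner: pass to a
sparse sublattice, rescale, and take for the $u_k$ the inverses of the groups
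implementing $\beta$ in the factors of one cell.
\end{Remark}

We come to the main result.

\begin{theorem}\label{thm:main}
Let $d\geq3$, and let $\sF$ and $\beta_t=\Ad e^{itQ}$ satisfy {\rm(i)--(v)}.
\begin{enumerate}
\item[(a)] If $\beta$ is internal, there is a primary vector $j^\mu$ of hermitian
local fields, of dimension $d-1$, such that $\partial_\mu j^\mu=0$ and $j^0$ is a
density for $Q$.
\item[(b)] If $Q=P_0$, there is a primary symmetric traceless tensor $T^{\mu\nu}$
of hermitian local fields, of dimension $d$, such that $\partial_\mu T^{\mu\nu}=0$
and $T^{00}$ is a density for $P_0$.
\end{enumerate}
The same conclusions hold for every $G$-covariant, $\beta$-invariant subnet of
$\sF$ in its vacuum representation.
\end{theorem}

\begin{proof}
We first show that the conclusions pass from a net $\sF$ satisfying (i)--(iii) to
such a subnet $\sB$. Let $P_\sB$ be the projection onto the vacuum space of $\sB$.
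It commutes with $U$. The modular groups are geometric, so by Takesaki's
theorem~\cite[thm.~IX.4.2]{Ta} it implements conditional expectations
$\sF(O)\to\sB(O)$ and commutes with the modular conjugations $J_O$.

If $\phi$ is a hermitian local field of $\sF$, then $P_\sB\phi(f)\Omega$ is
therefore one of $\sB$, with the same covariance and conservation properties. Every
element of the commutant of $\sB(O)$ on $P_\sB\sH$ is the restriction of an element
of $J_O\sB(O)J_O\subset\sF(O)'$. So~\eqref{eq:ward} is inherited as well.

Now let $\vartheta$ be a spatial reflection, and consider the doubled net
\[
\tilde\sF(O)=\sF(O)\,\bar\otimes\,\sF(\vartheta O).
\]
It satisfies (i)--(iii), with the representation
$U(g)\otimes U(\vartheta g\vartheta)$. By proposition~\ref{prop:double} below, its
symmetry $\beta\otimes\beta$ is locally inner. Theorem~\ref{thm:inner} applies to
$\tilde\sF$, and $\sF\otimes1$ is a subnet.
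\end{proof}

\section{Summary and outlook}
We have derived the existence of Noether currents and of the stress tensor for
conformal nets with discrete spectrum from two qualitative assumptions, local
covariance and completeness. By the statement on subnets, the result extends to
orbifolds of complete theories, for the symmetries which lift. In particular, a
conformal net without a stress tensor cannot be embedded in a complete theory.

The regularity needed for the pointlike limit turned out to be automatic. Large
values of the local charges cancel within small clusters, because the vacuum is
neutral and rare events decouple. Nothing is claimed about the convergence of the
canonical local generators themselves.

The currents are closable operators affiliated with the net, and we have not
constructed a common invariant domain for them. If every primary vector is created
from the vacuum by a Wightman field affiliated with the net, as the usual
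state-field correspondence requires, then the currents are among these Wightman
fields.

Our argument leaves two cases open. The conjecture of~\cite{BCM} also covers
theories with generalized symmetries on which $\beta$ acts trivially, such as gauge
theories with a finite one-form symmetry, and these violate (iv) or (v). For
theories which are not conformal, the construction in the appendix still applies,
but a substitute for section~\ref{sec:estimates} is needed, together with some
uniformity at short distances.

\appendix
\section{Local innerness in the doubled theory}\label{app:double}
We cut two copies of a torus into small closed pieces, by a sequence of local
changes of topology. Completeness makes each step a local change of the generator.
The resulting cocycles are then lifted to $\bR^n$, much as in the torus trick
of~\cite{Ha}. The idea of looking for local generators in the doubled theory is
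taken from~\cite{MT}.

\begin{proposition}\label{prop:double}
Under {\rm(i)--(v)}, the symmetry $\beta\otimes\beta$ of $\tilde\sF$ is locally
inner.
\end{proposition}

\begin{proof}
\emph{The manifolds.} Let $\bT=\bR^n/\bZ^n$, and let $1/\eta$ be a large integer.
Let $D_1,\dots,D_m$ be the open balls of radius $\sqrt n\,\eta$ centred at the
points of $\eta\bZ^n/\bZ^n$. They cover $\bT$. Colour them so that balls of the
same colour are at distance greater than $\eta$. This needs a number $\kappa$ of
colours which depends only on $n$. We number the balls colour by colour.

Let $S_k\subset S_k'$ be the balls concentric with $D_k$ of radii $\eta/8$ and
$\eta/4$. Choose functions $0\leq h_k\in\sD(D_k)$ which vanish on all the $S_j$ and
satisfy $\sum_kh_k\geq1$ outside $\bigcup_jS_j'$. By Sard's theorem there is a
common regular value $v\in(0,1)$ of the partial sums. Put
\[
\Sigma_k=\Big\{(x,z)\in\bT\times\bR:\ z^2+\sum_{i\leq k}h_i(x)=v\Big\},\qquad
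k=0,\dots,m .
\]
These are closed hypersurfaces. We give them the induced metric and the boundary
orientation. The projection $\pi$ onto $\bT$ does not increase distances.

The manifold $\Sigma_0$ consists of two flat tori with opposite orientations.
The manifolds $\Sigma_k$ and $\Sigma_{k-1}$ coincide over the complement of
$\operatorname{supp}h_k$, and both consist of two flat balls over $S_k$. Finally,
$\Sigma_m$ is a disjoint union of closed manifolds, one over each $S'_j$. For open
$W\subset\bT$ we put $\sB_k(W)=\sF_{\Sigma_k}(\pi^{-1}W)$, and we write
$Q_k=Q_{\Sigma_k}$.

\emph{A common Hilbert space.} By (iv), the algebras
$\sB_k(\bT\setminus\bar D_k)$ and $\sB_{k-1}(\bT\setminus\bar D_k)$ are isomorphic.
Their commutants contain the type III algebra of a flat ball, so they are properly
infinite. On separable Hilbert spaces such an isomorphism is implemented by a
unitary~\cite[sec.~V.3]{Ta}. We use these unitaries to identify all the spaces
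$\sH_{\Sigma_k}$.

Then $\sB_k(W)=\sB_{k-1}(W)$ if $W\cap\bar D_k=\emptyset$. For arbitrary $W$, the
algebra $\sB_k(W)$ commutes with the common algebra of the complement of
$\bar W\cup\bar D_k$. So (v) gives
\[
\sB_k(W)\subset\sB_{k-1}\big((W\cup D_k)^\epsilon\big)\qquad\text{for all }\epsilon>0,
\]
and the same holds with $k$ and $k-1$ interchanged.

Take $\epsilon=\eta/2m$. While we pass through the balls of one colour, the
neighbourhood added around one of them never reaches another. So $W$ grows by at
most $(2\sqrt n+1)\eta$ per colour. With $\rho=\kappa(2\sqrt n+1)\eta$ we obtain
\begin{equation}\label{eq:spread}
\sB_k(W)\subset\sB_l(W^\rho)\qquad\text{for all }0\leq k,l\leq m .
\end{equation}

\emph{The cocycles on the torus.} Put $\gamma^k_t=\Ad e^{itQ_k}$ and
$u_k(t)=e^{itQ_k}e^{-itQ_{k-1}}$. Then
\begin{equation}\label{eq:torus}
\gamma^k_t=\Ad u_k(t)\circ\gamma^{k-1}_t,\qquad
u_k(s+t)=u_k(s)\,\gamma^{k-1}_s(u_k(t)).
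\end{equation}
Let $|t|\leq\tau$, and let $W$ be the set of points at distance greater than $\tau$
from $D_k$. By (iv), $\gamma^k_{-t}$ and $\gamma^{k-1}_{-t}$ agree on $\sB_k(W)$. So
$u_k(t)$ commutes with this algebra. By (v) and~\eqref{eq:spread},
$u_k(t)\in\sB_0(D_k^{2\tau+\rho})$.

The algebras $\sB_m(S_j')$ belong to closed manifolds. By (iv) they are commuting
$\gamma^m$-invariant type I factors which generate all bounded operators. Hence
$e^{itQ_m}=\prod_{j=1}^mv_j(t)$, with continuous unitary groups $v_j$ in
$\sB_m(S_j')$. We continue the sequence by setting
\[
e^{itQ_{m+j}}=\prod_{i>j}v_i(t),\qquad u_{m+j}(t)=v_j(t)^*,\qquad j=1,\dots,m .
\]
Then~\eqref{eq:torus} holds for all $k\leq2m$, and $\gamma^{2m}=\id$. The
automorphisms $\gamma^{m+j}_t$ preserve each factor $\sB_m(S_i')$.

In view of~\eqref{eq:spread}, we can now fix $\eta$ and $\tau$ so small that the
following holds for all $k\leq2m$ and $|t|\leq\tau$. The unitaries $u_k(t)$ lie in
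the algebra $\sB_0$ of a ball of radius $1/20$ which depends only on $k$, and
\begin{equation}\label{eq:range}
\gamma^k_t(\sB_0(W))\subset\sB_0(W^{1/20}).
\end{equation}

\emph{Lifting.} For a ball $W\subset\bR^n$ of radius less than $1/2$, assumption
(iv) identifies $\tilde\sF(W)$ with the algebra $\sB_0$ of its image in $\bT$. These
identifications are compatible with inclusions and with $\bZ^n$-translations. Choose
a lift $u_k(t)\in\tilde\sF(W_k)$ of each cocycle, with $W_k$ of radius $1/20$.
Define $\beta^k_t$ from $\beta^0=\beta\otimes\beta$ as in
definition~\ref{def:inner}.

We claim that $\beta^k_t$ corresponds to $\gamma^k_t$ on $\tilde\sF(W)$ for every
ball $W$ of radius $1/20$, with values in the algebra of the concentric ball of
radius $1/10$. For $k=0$ this is (iv). Assume it for $k-1$. At most one lattice
translate of $W_k$ meets the ball of radius $1/10$, and such a translate lies in the
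concentric ball of radius $1/5$. So $\beta^k_t$ is computed on $\tilde\sF(W)$ inside
this last ball, exactly as $\gamma^k_t$ is computed in~\eqref{eq:torus}.
By~\eqref{eq:range}, the result lies again in the algebra of the ball of radius
$1/10$. This proves the claim.

The cocycle identities in definition~\ref{def:inner} now follow
from~\eqref{eq:torus}. Moreover $\beta^{2m}_t$ is the identity on the algebras of
all balls of radius $1/20$. It is locally normal, so by additivity it is the
identity.
\end{proof}

\end{document}
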